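# Quantum order by disorder: the nematic phase of the J₁–J₂ Heisenberg antiferromagnet at large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-$S$ Heisenberg model on the square lattice with $0<|J_1|<2J_2$ spontaneously breaks the lattice rotation symmetry, for all large $S$ and all temperatures $0\le T\le cJ_2S^2$. This establishes the Ising-nematic phase predicted by Chandra, Coleman and Larkin. The result includes the ground state, where the order is selected by zero-point fluctuations alone. The proof combines local bosonization with a variational Peierls argument. It uses neither reflection positivity nor a spectral gap.

## 1. The problem and the result

Consider quantum spins $\mathbf S_x$ of size $S$ on the square lattice, with nearest-neighbour and diagonal couplings:

$$\mathcal H=J_1\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y+J_2\sum_{\langle\langle xy\rangle\rangle}\mathbf S_x\cdot\mathbf S_y .$$

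We choose units with $J_2=2$ and $J_1=4g$, and assume $0<|g|<1$.

A classical ground state has Néel order on each of the two sublattices, with an arbitrary angle between them. Spin-wave theory predicts that fluctuations select the collinear arrangements, namely horizontal or vertical stripes. This is the standard example of *order by disorder* [1]. Chandra, Coleman and Larkin [2] predicted in 1990 that the choice between the two stripe directions survives at positive temperature, although magnetic order does not.

**Previous results.**

- Biskup, Chayes and Kivelson [3] proved the prediction for *classical two-component* spins, using chessboard estimates. Biskup and Kotecký [4] refined their result.
- Biskup, Chayes and Starr [5] proved order by disorder for some large-spin quantum models, including the compass and 120° models. They need reflection positivity and $T\gg S^{3/2}$, where the selection is thermal. Their criterion for reflection positivity fails here, because the coupling $J_1+2J_2\cos\xi$ across a line changes sign.
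- Quantum Pirogov–Sinai theory [6], and the recent theorem of Yin and Lucas for gapless magnets [7], treat perturbations of classical models satisfying a Peierls condition. Here the two phases are joined by a continuous path of classical ground states.
- Rigorous spin-wave free energies [8] concern unfrustrated ferromagnets.

To my knowledge, the prediction had not been proved for any quantum spin, or for classical three-component spins.

For a nearest-neighbour bond put

$$b_{xy}=\pm\,\mathbf S_x\cdot\mathbf S_y/(S+1)^2 ,$$

with sign $+$ for horizontal and $-$ for vertical bonds. Then $\|b_{xy}\|\le1$, and a 90° lattice rotation reverses the sign of $b$.

**Theorem.** *For every $0<|g|<1$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds whenever $T\ge0$ and $1/S+T/S^2<\delta$.*

*(a) There is an integer $\ell$ such that, on every torus of side $N\ell$ with $N\ge4$, the Gibbs state satisfies $\langle b_{xy}b_{x'y'}\rangle\ge1-\varepsilon$ for all pairs of bonds. At $T=0$, the Gibbs state means its limit as $T\downarrow0$.*

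*(b) On $\mathbb Z^2$ there are translation-invariant KMS states $\omega^\pm$ (ground states if $T=0$) with $\pm\omega^\pm(b_{xy})\ge1-\varepsilon$ for every bond.*

**Corollary.** *At low temperature, the classical model with spins in $\mathbb S^2$ has two translation-invariant Gibbs measures satisfying the analogue of (b).*

Correlations decay exponentially for $T\ge CS^2$ [9]. So there is a phase transition, and the temperature range is optimal up to a constant. We make no claim about small $S$ or about critical exponents.

**Method.** Michoel and Nachtergaele [10] analysed the XXZ kink by rotating each spin into the frame of a classical ground state, pinning that state, and comparing with free bosons below an occupation-number cutoff. We apply this idea in small cells, pinned by *measuring* their boundary spins (§3). This produces a classical double-well functional, in which domain walls are expensive (§4) and cuts through a single phase are cheap (§5). Section 6 turns such comparisons into probability estimates.

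The symmetry exchanging the phases is a lattice rotation, so it cannot be applied inside a contour. We replace the usual spin flip by an induction on the size of the torus (§7).

## 2. Notation

Until §8 we assume $T>0$.

**Parameters.** Put

$$\theta=S+T,\qquad \hbar=\theta/S^2,\qquad k=\lceil\theta/S\rceil,\qquad m=2\lceil\log^2\hbar\rceil .$$

Let $K$ be a large integer, and let $\ell$ be the least multiple of $m$ with $\ell\ge K\hbar^{-1/2}$.

Constants $c,C>0$, including those implicit in $\asymp$ and $O(\cdot)$, depend only on $g$, and **not on $K$**. We take $\hbar$ small depending on $g$ and $K$. The symbol $o(\cdot)$ refers to $\hbar\to0$ at fixed $g,K$, uniformly in everything else. Note that $S\ge1/\hbar$, that $\log(1/\hbar)=o(m)$, and that $m^j\hbar^a=o(1)$ for fixed $j,a>0$. Also

$$K^2S^2\le\theta\ell^2\le2K^2S^2. \tag{1}$$

**Geometry.** Tile the torus $\Lambda$ of side $N\ell$, $N\geq4$, by $\ell\times\ell$ *blocks* $B$, and tile each block by $m\times m$ *cells* $Q$. By (1), an error $o(\theta)$ per site is at most $S^2$ per block. We write $|D|$ for the number of sites of $D$ and $\#D$ for its number of blocks.

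Blocks are *adjacent* if they share a side or a corner. The $3\times3$ square of blocks centred at $B$ is $\hat B$. The set $\partial D$ consists of the blocks of $D$ adjacent to a block outside $D$.

The *rim* of a cell is its outermost layer of sites, and $Q^\circ$ is the rest. Its *markers* are its lower-left corner $x_Q\in(m\mathbb Z)^2$ and $x_Q'=x_Q+e_1$. For a *unit field* $v$, meaning one with values in $\mathbb S^2$, put

$$t_Q=v_{x_Q}\cdot v_{x_Q'},\qquad\text{and let}\qquad \sigma_Q=b_{x_Qx_Q'} .$$

The operators $\sigma_Q$ commute. We write $t_U$ and $\sigma_U$ for averages over the cells of $U$.

**Energy.** For an $\mathbb R^3$-valued field $v$ and a plaquette $p$, let $\alpha_p,\beta_p$ be the sums of $v$ over the two diagonals of $p$. Define

$$h_p(v)=|\alpha_p|^2+|\beta_p|^2+2g\,\alpha_p\cdot\beta_p,\qquad \mathcal E_U=\sum_{p\subset U}h_p,\qquad \mathcal D_U=\sum_{p\subset U}\big(|\alpha_p|^2+|\beta_p|^2\big).$$

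Then $(1-|g|)\mathcal D_U\le\mathcal E_U\le2\mathcal D_U$. Inequalities between real quadratic forms also hold for fields of self-adjoint operators, since a nonnegative form is a sum of squares. Set $H_U=\mathcal E_U(\mathbf S)$. Then $H=H_\Lambda$ equals $\mathcal H$ plus a constant.

Each site of a cell is joined to a marker by at most $m^2$ diagonals. Hence

$$|z_x|^2\le m^2\mathcal D_Q(z)\quad(x\in Q)\qquad\text{if $z$ vanishes at the markers.} \tag{2}$$

We often take $z=v-n$, where $n$ is the zero-energy field agreeing with $v$ at the markers. In that case $\mathcal D_Q(z)=\mathcal D_Q(v)$.

Put $\kappa^+_x=(-1)^{x_2}$ and $\kappa^-_x=(-1)^{x_1}$. If $u=\kappa^\pm v$, then $\mathcal D_U(v)$ is the sum of $|u_x-u_y|^2$ over the diagonals of plaquettes in $U$.

**Projection to the sphere.** We use a device of Hardt, Kinderlehrer and Lin [11]. Let $a$ be uniform in the ball $|a|\le1/2$ of $\mathbb R^3$. Let $\Pi_a(y)$ be the point where the ray from $a$ through $y$ meets $\mathbb S^2$. This map fixes $\mathbb S^2$ and is a uniformly Lipschitz function of $(y-a)/|y-a|$. Thus $|\Pi_ay-\Pi_ay'|\le C|y-y'|/|y-a|$, and

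$$\mathbb E_a|\Pi_ay-\Pi_ay'|^2\le C|y-y'|^2 . \tag{3}$$

**Free energy.** For a state $\omega$ with marginal $\omega_U$, define

$$\mathsf S_U(\omega)=-\operatorname{tr}\omega_U\log\omega_U-|U|\log k,\qquad F_U(\omega)=\omega(H_U)-T\mathsf S_U(\omega).$$

We have $\mathsf S_U\le|U|\log(3/\hbar)$. Since $h_p\ge0$ and entropy is subadditive, $F_{U\sqcup V}\ge F_U+F_V$. The Gibbs state $\rho$ minimizes $F_\Lambda$, with minimum $F_*$.

## 3. Spin waves in a cell

For $\xi\in[-\pi,\pi]^2$ and $|t|\le1$, write $c_i=\cos\xi_i$ and

$$\mu=4\big(1+c_1c_2+g(c_1+c_2)\big),\qquad \mu_t=4\big(1-c_1c_2+gt(c_1-c_2)\big).$$

Since $|c_1\pm c_2|\le1\pm c_1c_2$, we have $\mu\asymp 1+c_1c_2$ and $\mu_t\asymp1-c_1c_2$. Define

$$\phi(x)=T\log\big(2k\sinh(S\sqrt x/T)\big),\qquad f(t)=\int\phi(\mu\mu_t)\,\frac{d\xi}{(2\pi)^2},\qquad f_0=f(1).$$

The function $\phi$ is increasing. Since $1\le(\sinh y)/y\le e^y$,

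$$0\le\phi(x)-\tfrac T2\log x-T\log(2kS/T)\le S\sqrt x,\qquad 0\le T\log(2kS/T)\le4\theta. \tag{4}$$

**Lemma 1.** *We have $|f(t)|\le C\theta$ and $f(t)-f_0\asymp\theta(1-t^2)$.*

*Proof.* The first claim follows from (4). The product formula for $\sinh$ gives

$$-x^2\phi''(x)=\frac T2\sum_{j\in\mathbb Z}\Big(1+\frac{\pi^2j^2T^2}{S^2x}\Big)^{-2}\asymp T+S\sqrt x .$$

As $\mu_t$ is affine in $t$,

$$-f''(t)\asymp\int\big(T+S\sqrt{\mu\mu_t}\big)\Big(\frac{c_1-c_2}{1-c_1c_2}\Big)^2d\xi\asymp\theta .$$

Exchanging $\xi_1$ and $\xi_2$ shows that $f$ is even. Now integrate twice. ∎

For $\Omega\in\mathbb S^2$, let $\pi_\Omega$ be the uniform mixture of the top $k$ eigenvectors of $\Omega\cdot\mathbf S$. Its normalized entropy $\mathsf S$ is zero, and its mean spin is $(S-\frac{k-1}2)\Omega$.

Let $v$ be a unit field on a union of cells $U$. Define $\mathcal F_U(v)$ as the minimum of $F_U$ over states of the form

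$$\Big(\bigotimes_{x\text{ in a rim}}\pi_{v_x}\Big)\otimes(\text{any state of the interiors}).$$

The interiors decouple. Thus $\mathcal F_U$ is exactly a sum of one term for each cell and one for each plaquette of $U$ not inside a cell. Each term depends only on the rim values in that cell or plaquette.

Call $v$ *relaxed* if, in each cell, it minimizes $\mathcal D_Q$ among unit fields with the same rim values. Put

$$\mathcal G_U(v)=S^2\mathcal D_U(v)+\theta m^2\sum_{Q\subset U}(1-t_Q^2).$$

**Proposition 2.** *For every unit field,*
$$\mathcal F_U(v)\le f_0|U|+C\mathcal G_U(v)+o(\theta)|U|.$$
*For every relaxed unit field,*
$$\mathcal F_U(v)\ge f_0|U|+c\,\mathcal G_U(v)-o(\theta)|U|.$$

*Proof.* There are $O(|U|/m)$ terms involving rim spins. In each we may replace $\mathbf S_x$ by $Sv_x$ at a cost $O(\theta)$. Plaquettes between cells then contribute $S^2h_p(v)$. A cell contributes $\Phi(H^{\rm sp})$, where

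$$\Phi(H')=-T\log\big(k^{-|Q^\circ|}\operatorname{tr}e^{-H'/T}\big),\qquad H^{\rm sp}=\mathcal E_Q(X),$$

with $X_x=Sv_x$ on the rim and $X_x=\mathbf S_x$ in $Q^\circ$.

Let $t=t_Q$, and let $d$ be the minimum of $\mathcal D_Q$ over all $\mathbb R^3$-valued extensions of the rim values. By (3), some unit extension has $\mathcal D_Q\le Cd$. By Lemma 1 it therefore suffices to prove

$$cS^2d-o(\theta m^2)\le\Phi(H^{\rm sp})-m^2f(t)\le CS^2d+o(\theta m^2). \tag{5}$$

*Step 1: large gradients.* The expectation of a nonnegative quadratic form is at least its value at the means. So $H^{\rm sp}\ge cS^2d$. Using a product of states $\pi_\Omega$ for the upper bound, we obtain

$$cS^2d-\theta m^2\log(3/\hbar)\le\Phi(H^{\rm sp})\le CS^2d+C\theta m^2 .$$

This proves (5) if $d\ge\hbar m^3$. From now on assume $d<\hbar m^3$.

*Step 2: the boson model.* Let $n$ be the zero-energy field agreeing with $v$ at the markers. By (2), $|v_x-n_x|^2\le m^5\hbar$ on the rim. There we write

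$$v_x-n_x=u_x-\tfrac12|v_x-n_x|^2n_x,\qquad u_x\perp n_x .$$

Choose a unit vector $\nu$ orthogonal to all $n_x$, and put $\tau_x=\nu\times n_x$. On the Fock space over $Q^\circ$, with canonical pairs $\hat q_x,\hat p_x$, define

$$H^{\rm bo}=\mathcal E_Q(Y),\qquad Y_x=Su_x\ \text{ on the rim},\qquad Y_x=\sqrt S(\hat q_x\tau_x+\hat p_x\nu)\ \text{ in }Q^\circ .$$

Completing the square shows that $H^{\rm bo}$ is unitarily equivalent to

$$S^2d'+S\big(\langle\hat q,M_t\hat q\rangle+\langle\hat p,M\hat p\rangle\big).$$

Here $d'$ is the minimum of $\mathcal E_Q$ over extensions of $u$ that are pointwise orthogonal to $n$. The matrices $M,M_t$ are the restrictions to $Q^\circ$ of the convolution operators with symbols $\mu,\mu_t$. Indeed, $\tau_x\cdot\tau_y$ equals $t$, $-t$ and $-1$ on horizontal, vertical and diagonal bonds respectively.

The form $\mathcal D_Q$ splits into parts parallel and orthogonal to $n$. The parallel part contributes $O(m^{11}\hbar^2)$ to $d$, as one sees by extending it by zero. Hence

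$$cS^2d-o(\theta)\le S^2d'\le2S^2d .$$

Moreover $\Phi(H^{\rm bo})=S^2d'+\sum_j\phi(x_j)$, where the $x_j$ are the eigenvalues of $MM_t$. By (2), both matrices lie between $cm^{-4}$ and $16$. So $x_*\le x_j\le256$, with $x_*=c^2m^{-8}$.

Imposing twisted periodic boundary conditions on $Q^\circ$ changes $M$ and $M_t$ by rank $O(m)$. For almost every twist the new matrices are positive definite. The number of eigenvalues of $MM_t$ below $x$ equals the number of negative eigenvalues of $M_t-xM^{-1}$, and also of $M-xM_t^{-1}$. So this number changes by $O(m)$.

The function $\tilde\phi(x)=\phi(\max(x,x_*))$ is monotone, with oscillation $O(\theta\log m)$ on $[0,256]$. Averaging over twists gives

$$\sum_j\phi(x_j)=|Q^\circ|\int\tilde\phi(\mu\mu_t)\frac{d\xi}{(2\pi)^2}+O(\theta m\log m)=m^2f(t)+o(\theta m^2).$$

The last step uses (4) and the integrability of $\log(1-c_1^2c_2^2)$. Thus (5) holds for $H^{\rm bo}$.

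*Step 3: comparison.* As in [10], embed the spin space in Fock space by the Holstein–Primakoff map in the rotated frames:

$$n_x\cdot\mathbf S_x=S-\mathcal N_x,\qquad(\tau_x+i\nu)\cdot\mathbf S_x=\sqrt{S-\mathcal N_x/2}\,(\hat q_x+i\hat p_x).$$

Let $\mathcal N=\sum_x\mathcal N_x$ be the boson number, and let $R=S\hbar^{9/10}\ge\hbar^{-1/10}$. Note that $H^{\rm sp}=\mathcal E_Q(X-Sn)$.

On $\{\mathcal N\le3R\}$, the components of $X_x-Sn_x$ and $Y_x$ have norm $O(\sqrt{SR})$ and differ by $O(R)$. On this subspace the quadratic forms of the two Hamiltonians therefore differ by

$$O(m^2R\sqrt{SR})=O(m^2\hbar^{7/20}\theta)=o(\theta).$$

Both fields vanish at the markers, and $|X_x-Sn_x|^2=|Y_x|^2=S(2\mathcal N_x+1)$ in $Q^\circ$. By (2), both Hamiltonians are at least $\lambda\mathcal N$, where $\lambda=cm^{-4}S$.

Take smooth functions $\chi_1,\chi_2$ of $\mathcal N/R$ with $\chi_1^2+\chi_2^2=1$, supported in $[0,2]$ and $[1,\infty)$ respectively. Let $H'$ be either Hamiltonian and $H''$ the other. Since $H'$ changes $\mathcal N$ by at most two, the IMS localization error $\frac12\sum_i[\chi_i,[\chi_i,H']]$ has norm $O(m^2SR/R^2)=o(\theta)$. Hence

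$$H'\ge\chi_1H''\chi_1+\chi_2\lambda\mathcal N\chi_2-o(\theta).$$

The min–max principle, applied with the isometry $\psi\mapsto\chi_1\psi\oplus\chi_2\psi$, gives

$$e^{-\Phi(H')/T}\le e^{o(\theta)/T}\Big(e^{-\Phi(H'')/T}+k^{-|Q^\circ|}\operatorname{tr}\mathbf 1_{\mathcal N\ge R}\,e^{-\lambda\mathcal N/T}\Big).$$

Since $\lambda R=cm^{-4}\hbar^{-1/10}\theta$, the last term in the bracket is at most

$$e^{-\lambda R/2T}\Big(\frac{1+2T/\lambda}{k}\Big)^{|Q^\circ|}\le e^{-\lambda R/2T}(Cm^4)^{m^2}\le e^{-\theta m^4/T}.$$

Steps 1 and 2 give $\Phi(H'')\le C\theta m^3$, so this is smaller than the first term. Thus $|\Phi(H^{\rm sp})-\Phi(H^{\rm bo})|\le C\theta$, which proves (5). ∎

We reach arbitrary states by measurement. Let $U\subset D$ be unions of cells and $\omega$ a state on $D$. Measure every rim spin in $U$ with the coherent-state POVM $(2S+1)|\Omega\rangle\langle\Omega|\,d\Omega$, where $d\Omega$ is normalized. Given the outcome $\Omega$, let $\omega'_\Omega$ be the conditional state of the unmeasured spins. Put $\omega_\Omega=\bigotimes_x\pi_{\Omega_x}\otimes\omega'_\Omega$.

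**Lemma 3.** *We have $\mathbb E\,F_D(\omega_\Omega)\le F_D(\omega)+o(\theta)|U|$. For distinct cells $Q_i\subset U$, we have $\mathbb E\prod_it_{Q_i}(\Omega)=\omega(\prod_i\sigma_{Q_i})$.*

*Proof.* The identity $(2S+1)\int\Omega\,|\Omega\rangle\langle\Omega|\,d\Omega=\mathbf S/(S+1)$ of [12] gives the second claim. It also shows that the averaged operation multiplies each measured spin operator by $1-O(k/S)$. So the mean energy changes by $O(\theta j)$, where $j\le4|U|/m$ is the number of measured spins.

Put $\eta(x)=-x\log x$, and let $P$ be the density of the outcome. By concavity,

$$\operatorname{tr}\eta(\omega)\le(2S+1)^j\!\int\!\operatorname{tr}\eta\big(\langle\Omega|\omega|\Omega\rangle\big)d\Omega=j\log(2S+1)+\int\!\eta(P)\,d\Omega+\mathbb E\operatorname{tr}\eta(\omega'_\Omega).$$

Since $\int\eta(P)\le0$, the mean entropy loss is at most $j\log(3/\hbar)=o(|U|)$. ∎

## 4. Domain walls are expensive

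**Lemma 4.** *For every state $\omega$ and block $B$, we have $F_B(\omega)\ge f_0|B|-S^2$ and*

$$F_{\hat B}(\omega)\ge f_0|\hat B|-CS^2+cKS^2\,\omega\Big(\sqrt{1-|\sigma_{\hat B}|}\Big).$$

*Proof.* Measure the rims and extend the outcome to a relaxed field. Lemma 3 and Proposition 2 give the first bound.

For each fixed $j$, Lemma 3 gives $\mathbb E\,t_{\hat B}^j=\omega(\sigma_{\hat B}^j)+o(1)$, since the number of cells tends to infinity. By polynomial approximation, the same holds for the function $\sqrt{1-|\cdot|}$. It remains to prove, for unit fields $v$, that

$$K\sqrt{1-|t_{\hat B}|}\le CE,\qquad\text{where }E=1+\mathcal G_{\hat B}(v)/S^2. \tag{6}$$

This is a discrete Modica–Mortola estimate [13]. On the grid $\hat B\cap(2\mathbb Z)^2$, put $t(x)=v_x\cdot v_{x+e_1}$ and denote averages by bars. Then $\sum|\nabla t|^2\le C\mathcal D_{\hat B}(v)\le CE$. By (2), for $x\in Q$,

$$|t(x)-t_Q|\le2m\sqrt{\mathcal D_Q}\le\frac{\mathcal D_Q}{\hbar m^2}+\hbar m^4 .$$

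With (1), this gives $|\bar t-t_{\hat B}|\le CE/K^2$ and $\overline{1-t^2}\le CE/K^2$.

Let $\psi=\max(-1,\min(1,2t))$. Considering separately $|t(x)|\le3/4$ and $|t(x)|>3/4$, we find

$$|\psi(x)-\psi(y)|\le C|t(x)-t(y)|\sqrt{1-t(x)^2}+C|t(x)-t(y)|^2 .$$

By Cauchy–Schwarz, $\sum|\nabla\psi|\le C\ell E/K$. The Sobolev inequality $\|\psi-\bar\psi\|_2\le C\|\nabla\psi\|_1$ on a square grid then gives $\overline{\psi^2}-\bar\psi^2\le CE^2/K^2$.

Finally, both $1-\psi^2$ and $|\psi-t|$ are at most $1-t^2$. Therefore

$$1-|t_{\hat B}|\le1-\bar\psi^2+CE/K^2\le CE^2/K^2,$$

which is (6). ∎

## 5. Cutting through one phase is cheap

Let $D$ be a union of blocks and $s=\pm$. The *depth* of $x\in D$ is its $\ell^\infty$ distance to $D^c$. Fix a unit vector $e_3\in\mathbb R^3$. The free energy with boundary condition $s$ is

$$F^s(D)=\min_\omega\Big\{F_D(\omega)+16\sum_{x\text{ of depth }1}\omega\big(|\mathbf S_x-S\kappa^s_xe_3|^2\big)\Big\}.$$

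Since $h_p(\mathbf S)\le4\sum_{x\in p}|\mathbf S_x-S\kappa_x^se_3|^2$, product states give

$$F_*\le\sum_iF^s(D_i)\qquad\text{for every partition }\Lambda=\bigsqcup_iD_i. \tag{7}$$

The state $\pi_\Omega$ gives $|\mathbf S-S\Omega|^2$ the value $Sk\le2\theta$. So Lemma 4 and Proposition 2, the latter with $v=\kappa^se_3$, give

$$\big|F^s(D)-f_0|D|\big|\le S^2\,\#D. \tag{8}$$

**Proposition 5.** *For every state $\omega$ on $D$,*

$$F^s(D)\le F_D(\omega)+CS^2\sum_{B\in\partial D}\big(1+K\,\omega(1-s\sigma_B)\big).$$

No assumption is made on the direction of the spins or on the energy of $\omega$.

*Proof. Step 1: reduction to classical fields.* Let $U$ be the union of the blocks in $\partial D$. Measure the rims in $U$, fix the outcome $\Omega$, and extend it to a relaxed field $v$. Put

$$A=S^2\sum_{B\in\partial D}\big(1+K(1-st_B)\big),\qquad\Delta=\min_{v'}\mathcal F_U(v')-\mathcal F_U(v).$$

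The minimum is over unit fields equal to $\kappa^se_3$ at depth 1 and to $v$ at depth at least $\ell$.

Replace $\omega_\Omega$ by the product of its marginal on $D\setminus U$ and the minimizer defining $\mathcal F_U(v')$. Plaquettes joining $U$ to $D\setminus U$ keep their energy, because they meet $U$ only in rim sites of depth at least $\ell$. By subadditivity of entropy,

$$F^s(D)\le F_D(\omega_\Omega)+\Delta+o(\theta)|U|.$$

By Lemma 3, it suffices to show $\Delta\le CA$.

*Step 2: interpolation.* For multiples $r\in[0,\ell]$ of $m$, let $U_r\subset U$ be the set of sites of depth at most $r$. It is a union of cells. Put $E(r)=\mathcal G_{U_r}(v)$. For two such numbers with $r'-r\ge\sqrt\ell$, we claim

$$\Delta\le C\big(E(r')-E(r)\big)-cE(r)+C\lambda^2A,\qquad\text{where }\lambda=\frac{\ell}{r'-r}. \tag{9}$$

To prove this, we align the two sublattices in a thin layer and then turn their common direction to $e_3$ in a thick layer.

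Let $w$ be the largest multiple of $m$ not exceeding $(r'-r)/2K$. Then $w\ge m^2$ and, by (1), $S^2/w^2\le C\lambda^2\theta$. Among the $K$ disjoint layers $U_{r'-(i-1)w}\setminus U_{r'-iw}$, $1\le i\le K$, there is one, $L=U_{r_*}\setminus U_{r_*-w}$, with

$$\theta m^2\sum_{Q\subset L}(1-st_Q)\le\frac{\theta\ell^2}K\sum_{B\in\partial D}(1-st_B)\le2A. \tag{10}$$

Set $V=U_{r_*}\setminus U_r$, $u=\kappa^sv$ and $\tilde u_x=u_{2\lfloor x/2\rfloor}$, with the floor taken coordinatewise. For a plaquette in $V$, the aligned $2\times2$ squares meeting it form a rectangle in $V$ with sides at most 4. The even sites of this rectangle are connected by its diagonals. Hence $\mathcal D_V(\kappa^s\tilde u)\le C\mathcal D_V(v)$.

Also $|u_{x_Q}-u_{x'_Q}|^2=2(1-st_Q)$, so (2) gives

$$|u_x-\tilde u_x|^2\le C(1-st_Q)+Cm^2\mathcal D_Q(v)\qquad(x\in Q). \tag{11}$$

Let $\chi$ increase linearly from 0 to 1 between depths $r+1$ and $r_*-w$. Let $\zeta$ do so between depths $r_*-w+1$ and $r_*$. Extend both by constants. Define

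$$y=(1-\chi)e_3+\chi\big(\tilde u+\zeta(u-\tilde u)\big),\qquad v'=\kappa^s\,\Pi_ay .$$

Then $v'=\kappa^se_3$ at depth at most $r+1$, and $v'=v$ at depth at least $r_*$. By (3), (10) and (11),

$$\mathbb E_aS^2\mathcal D_{U_{r_*}}(v')\le CS^2\Big(\mathcal D_V(v)+\frac{|U|}{(r'-r)^2}+\frac1{w^2}\sum_{x\in L}|u_x-\tilde u_x|^2\Big)\le CS^2\mathcal D_V(v)+C\lambda^2A .$$

For the potential term, use $1-t_Q(v')^2\le|\Pi_ay_{x_Q}-\Pi_ay_{x_Q'}|^2$. The field $\tilde u$ takes the same value at both markers. So $|y_{x_Q}-y_{x'_Q}|^2$ is at most $2(1-st_Q(v))$ for $Q\subset L$, and at most $C/(r'-r)^2$ for the other cells of $U_{r_*}$. By (3) and (10), some choice of $a$ therefore satisfies

$$\mathcal G_{U_{r_*}}(v')\le C\big(E(r')-E(r)\big)+C\lambda^2A .$$

Only terms of $\mathcal F_U$ inside $U_{r_*}$ have changed. Proposition 2 on $U_{r_*}$ gives $\Delta\le C\mathcal G_{U_{r_*}}(v')-cE(r_*)+A$. This proves (9).

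*Step 3: hole filling* (Widman [14]). With the constants of (9), put $\tilde E=E+\Delta/c$ and $q=C/(C+c)<1$. Then

$$\tilde E(r)\le q\tilde E(r')+\lambda^2A .$$

Take $r_0=0$. For $j\le J=\lfloor\ell^{1/5}\rfloor$, let $r_j-r_{j-1}$ be the largest multiple of $m$ not exceeding $\ell/2j^2$. These steps are admissible, and the $j$th has $\lambda\le4j^2$. Since $E(0)=0$ and $E(r_J)\le C\ell^2A$, iteration gives

$$(1-q^J)\Delta/c\le Cq^J\ell^2A+16A\sum_{j\ge1}q^{j-1}j^4 .$$

As $q^J\ell^2=o(1)$, we conclude that $\Delta\le CA$. ∎

## 6. Conditioning the Gibbs state

**Lemma 6.** *Let $G\ge0$ be a function of the operators $\sigma_Q$, with Lipschitz constant $L_Q\le S$ in the variable $\sigma_Q$. Put $Z=\rho(e^{-G})$ and $\omega=Z^{-1}e^{-G/2}\rho\,e^{-G/2}$. Then*

$$\omega(G)\le\log\frac1Z,\qquad F_\Lambda(\omega)\le F_*+T\log\frac1Z+CS\sum_QL_Q .$$

*Proof.* The first bound is Jensen's inequality, since $\omega(e^G)=1/Z$.

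The state $\omega'=Z^{-1}\rho^{1/2}e^{-G}\rho^{1/2}$ has the same eigenvalues as $\omega$, and $\omega'\le\rho/Z$. By operator monotonicity of the logarithm,

$$F_\Lambda(\omega')-F_*=T\operatorname{tr}\omega'(\log\omega'-\log\rho)\le T\log(1/Z).$$

Because $\rho$ commutes with $H$,

$$F_\Lambda(\omega)-F_\Lambda(\omega')=\omega\big(H-e^{G/2}He^{-G/2}\big).$$

Each marker pair meets six plaquettes, and each plaquette meets at most one pair. The operator $\sigma_Q$ is a function of the total spin of its pair. By the selection rule for vector operators, $h_p(\mathbf S)$ is a sum of three operators of norm $O(S^2)$, which change this total spin by $-1$, $0$ and $1$ respectively.

Such a change alters $\sigma_Q$ by at most $2/S$, and hence $G$ by at most $2L_Q/S$. So conjugation by $e^{G/2}$ changes $h_p(\mathbf S)$ by $O(SL_Q)$ in norm. Summing over plaquettes finishes the proof. ∎

We also record that the markers represent all bonds. Suppose $F_\Lambda(\omega)\le F_*+S^2$. By (7), (8) and the entropy bound, $\omega(H)\le C\theta\log(1/\hbar)|\Lambda|$. Perpendicular bonds $xy,xy'$ of a plaquette $p$ satisfy

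$$(b_{xy}-b_{xy'})^2=\frac{\big(\mathbf S_x\cdot(\mathbf S_y+\mathbf S_{y'})\big)^2}{(S+1)^4}\le \frac{C}{S^{2}}\,h_p(\mathbf S).$$

Assign each bond to the cell $Q$ containing its left or lower endpoint. It is joined to the marker bond of $Q$ by $O(m)$ such steps. Hence

$$\operatorname*{avg}_{\text{bonds}}\ \omega\big((b_{xy}-\sigma_Q)^2\big)\le Cm^4\hbar\log(1/\hbar)=o(1). \tag{12}$$

Since $\rho$ is invariant under lattice rotations, it follows that $\rho(\sigma_\Lambda)=o(1)$.

## 7. The Peierls argument

We prove two statements together by induction.

- $\mathrm{Ord}(N)$: on the torus of $N\times N$ blocks, $\rho(\sigma_\Lambda^2)\ge1-4/K$.
- $\mathrm{Bal}(r)$: every union of blocks $D\subset\mathbb Z^2$ contained in a square of $r\times r$ blocks satisfies $|F^+(D)-F^-(D)|\le C_*S^2\,\#\partial D$.

For $r<N$, such a set has the same $F^s(D)$ and $\partial D$ in the torus as in the plane.

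**Lemma 7.** *There is $C_*\ge2$, depending only on $g$, such that $\mathrm{Ord}(N)$ implies $\mathrm{Bal}(N-1)$ whenever $K\ge400$.*

*Proof.* Let $\mathbb P$ be the joint law of the $\sigma_Q$ in $\rho$. Markov's inequality gives $\mathbb P(|\sigma_\Lambda|\ge1-40/K)\ge0.9$. Since $|\rho(\sigma_\Lambda)|\le0.1$, each of the two events $\{s\sigma_\Lambda\ge1-40/K\}$ has probability at most $0.6$. So each has probability at least $0.3$.

Apply Lemma 6 with $G=K(1-s\sigma_\Lambda)$, for which $Z\ge0.3e^{-40}$. We obtain states $\omega_N^s$ with

$$K\,\omega_N^s(1-s\sigma_\Lambda)\le42,\qquad F_\Lambda(\omega_N^s)\le F_*+S^2. \tag{13}$$

For any state, averaging over the $N^2$ block translates $D'$ of $D$ gives

$$\operatorname*{avg}_{D'}F_{D'}(\omega)\le\frac{\#D}{N^2}F_\Lambda(\omega). \tag{14}$$

For the energy, this follows from $h_p\ge0$. For the entropy it is Shearer's inequality, proved as follows. Order the blocks of $\Lambda$. The chain rule and strong subadditivity [15] give $\mathsf S_{D'}\ge\sum_{B\subset D'}\mathsf S(B\mid\text{all earlier blocks of }\Lambda)$. Now average over $D'$.

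Apply Proposition 5 to $\omega_N^s$ on each translate. By (13) and (14), for $\emptyset\ne D\ne\Lambda$,

$$F^s(D)\le\frac{\#D}{N^2}F_*+CS^2\,\#\partial D .$$

The same bound holds for $D^c$, and $\#\partial D^c\le8\,\#\partial D$. So (7) gives

$$F^s(D)\ge F_*-F^s(D^c)\ge\frac{\#D}{N^2}F_*-8CS^2\,\#\partial D .$$

These bounds do not depend on $s$. Take $C_*=\max(2,9C)$. ∎

**Lemma 8.** *If $K$ is large enough, depending only on $g$, then $\mathrm{Bal}(N-3)$ implies $\mathrm{Ord}(N)$ for every $N\ge4$.*

*Proof.* Given the values of the $\sigma_Q$, call a block $B$ *$s$-good* if $s\sigma_{\hat B}\ge1-1/K$. Call it *bad* if this holds for neither sign. We have

$$1-s\sigma_B\le9(1-s\sigma_{\hat B'})\qquad\text{for }B\subset\hat B', \tag{15}$$

so adjacent good blocks have the same sign.

A *contour* is a nonempty connected set $\gamma$ of blocks, with $n=\#\gamma$, such that:

1. every block outside $\gamma$ and adjacent to it is good;
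2. at least $n/9$ blocks of $\gamma$ are bad;
3. either $n<N/4$, or $\gamma$ contains a full row and a full column.

*Step 1: in each component $V$ of $\gamma^c$, the blocks adjacent to $\gamma$ have a common sign.* We use Timár's argument [16]. Mark the edges of the adjacency graph that join $\gamma$ to a $+$-good block of $V$. Every triangle contains zero or two marked edges.

Every cycle is a sum modulo 2 of triangles and possibly one prescribed row and one prescribed column. By condition 3, we can choose this row and column disjoint from $\gamma$ or inside $\gamma$. They then have no marked edges. Thus every cycle has an even number of marked edges.

If both signs occurred, a path in $V$ and a path in $\gamma$ would close up to a cycle with exactly one marked edge. This is impossible.

*Step 2: $\mathbb P(\gamma\text{ is a contour})\le3^{9n}e^{-Kn}$.* Let $\Gamma=\bigcup_{B\in\gamma}\hat B$. Fix the types ($+$, $-$ or bad) of its blocks, as they occur in some configuration having $\gamma$ as a contour. There are at most $3^{9n}$ choices.

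Let $d_B$ be the distance from $\sigma_{\hat B}$ to the interval prescribed by the type of $B$. Put $G=K^3\sum_{B\subset\Gamma}d_B$. The chosen types have probability at most $Z=\rho(e^{-G})$.

Suppose that $Z>e^{-Kn}$. Since $TK+CSK^3=o(S^2)$, Lemma 6 gives a state $\omega$ with

$$\sum_{B\subset\Gamma}\omega(d_B)\le n/K^2,\qquad F_\Lambda(\omega)\le F_*+S^2n. \tag{16}$$

Choose at least $n/225$ bad blocks of $\gamma$ whose squares $\hat B$ are disjoint. For each of them, $\sqrt{1-|\sigma_{\hat B}|}\ge K^{-1/2}(1-Kd_B)$. Apply Lemma 4 to these squares and to the remaining blocks of $\Gamma$. With (8) and (16), we get for either sign $s$

$$F_\Gamma(\omega)\ge F^s(\Gamma)+(c\sqrt K-C)S^2n. \tag{17}$$

Let $V_i$ be the components of $\gamma^c$, let $s_i$ be their signs from Step 1, and put $D_i=V_i\setminus\Gamma$. Each $B\in\partial D_i$ is adjacent to a block $B'\subset V_i\cap\Gamma$, which has type $s_i$. By (15), $1-s_i\sigma_B\le9(1/K+d_{B'})$. Each $B'$ is used at most eight times, and $\sum_i\#\partial D_i\le25n$. So Proposition 5 and (16) give

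$$\sum_iF_{D_i}(\omega)\ge\sum_iF^{s_i}(D_i)-CS^2n. \tag{18}$$

All but at most one of the $D_i$ fit in a square of $(N-3)\times(N-3)$ blocks. Indeed, if $n<N/4$, all components but one lie in the bounding rectangle of $\gamma$. Otherwise $\Gamma$ contains three consecutive rows and three consecutive columns, and there is no exception.

Let $s$ be the sign of the exceptional component, or either sign if there is none. By $\mathrm{Bal}(N-3)$, replacing every $s_i$ by $s$ in (18) costs at most $25C_*S^2n$. Add (17), and use superadditivity and (7):

$$F_\Lambda(\omega)\ge F_*+(c\sqrt K-C-25C_*)S^2n .$$

For large $K$ this contradicts (16). So $Z\le e^{-Kn}$.

*Step 3: long-range order.* A component of the bad blocks with fewer than $N/4$ blocks is a contour. Given a larger component, add a row and a column through it, together with all bad components meeting or adjacent to them. The result has at most $2N$ good blocks, so it is a contour with $n\ge N$.

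Fix blocks $B,B'$. At most $C^n$ connected sets of size $n$ come within block distance $n$ of $B$ or $B'$. By Step 2, for large $K$, with probability at least $1-1/K$ none of these sets, for any $n$, is a contour.

On this event every bad component has fewer than $N/4$ blocks, and $B,B'$ lie outside its bounding rectangle. They are therefore good, and they lie in the same component of its complement.

Join $B$ to $B'$ by a path that meets each bad component in at most one consecutive stretch. By Step 1, the blocks just before and just after each stretch have the same sign. Hence $B$ and $B'$ have the same sign. It follows that

$$\rho(\sigma_{\hat B}\sigma_{\hat B'})\ge(1-1/K)^3-1/K\ge1-4/K .$$

Averaging over $B$ and $B'$ gives $\mathrm{Ord}(N)$. ∎

## 8. Proofs of the main results

*Proof of the Theorem.* By (8), $\mathrm{Bal}(1)$ holds. Lemmas 7 and 8 then give $\mathrm{Ord}(N)$ for every $N\ge4$. The smallness required of $\hbar$ does not depend on $N$.

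(a) Let $\bar b$ be the average of all bond variables, and write $\|X\|_\rho^2=\rho(X^*X)$. By $\mathrm{Ord}(N)$,

$$\operatorname*{avg}_Q\|\sigma_Q-\sigma_\Lambda\|_\rho^2\le1-\rho(\sigma_\Lambda^2)\le4/K .$$

With (12), this gives $\|\bar b-\sigma_\Lambda\|_\rho=o(1)$ and $\operatorname{avg}\|b_{xy}-\bar b\|_\rho^2\le C/K$. By translation and rotation invariance, $\|b_{xy}-\bar b\|_\rho$ is the same for all bonds. So $\|b_{xy}-\sigma_\Lambda\|_\rho\le CK^{-1/2}$ for every bond.

All these operators are real matrices in the standard basis, so their correlations are real. We conclude that $\rho(b_{xy}b_{x'y'})\ge1-CK^{-1/2}$.

(b) By (12) and (13), $s\,\omega_N^s(\bar b)\ge1-C/K$. Average $\omega_N^s$ over all lattice translations, and take a weak limit point $\omega^s$ as $N\to\infty$. By (13) and the concavity and subadditivity of entropy, $\omega^s$ minimizes the free energy per site. Such translation-invariant minimizers are KMS states [17, §6.2]. Since $\|b_{xy}\|\le1$, both horizontal and vertical bonds satisfy $s\,\omega^s(b_{xy})\ge1-2C/K$.

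Choose $K$ large in terms of $g$ and $\varepsilon$, and then $\delta$ small. This proves the theorem for $T>0$. For $T=0$, let $T\downarrow0$ along a sequence on which $\ell$ is constant. The bounds pass to the limit, and limit points of KMS states as $T\downarrow0$ are ground states [17, §5.3]. ∎

*Proof of the Corollary.* Fix $0<\tau<\delta$. Let $\mathsf f_S(\lambda)$ be the free energy per site of $S^{-2}\mathcal H-\lambda\sum b_{xy}$ at temperature $\tau$. For large $S$, the trial states $\omega^\pm$ give

$$\mathsf f_S(\lambda)\le\mathsf f_S(0)-2(1-\varepsilon)|\lambda| .$$

By Lieb's classical limit theorem [12], $\mathsf f_S(\lambda)-\mathsf f_S(0)$ converges to the corresponding classical difference as $S\to\infty$. So the inequality also holds classically.

By the variational principle, translation-invariant Gibbs measures at $\pm\lambda>0$ then satisfy $\pm\langle b_{xy}\rangle\ge1-2\varepsilon$. Their limit points as $\lambda\to0^\pm$ are the required measures, since $\varepsilon$ was arbitrary. ∎
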